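# Good filtrations on Ext groups for the first Frobenius kernel: singular weights and small primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a simple, simply connected algebraic group in characteristic $p$, with Coxeter number $h$. Parshall and Scott proved that $\operatorname{Ext}^n_{G_1}(L,L')^{[-1]}$ has a good filtration when $L,L'$ are $p$-regular simple $G_1$-modules, $p\ge 2h-2$ is odd, and Lusztig's character formula holds. We remove the regularity hypothesis and lower the bound to $p>h$. We deduce this from a general theorem that holds for every good prime and assumes no character formula. That theorem also gives a good filtration on $\operatorname{Ext}^n_{G_1}(\Delta(\lambda),\nabla(\mu))^{[-1]}$ for all dominant $\lambda,\mu$, including when $p<h$. Along the way we show that $H^{\rm odd}(G_1,k)=0$ for every odd prime.

## 1. Introduction

Let $G$ be simple and simply connected over an algebraically closed field $k$ of characteristic $p>0$, split over $\mathbb F_p$. We follow [J], but write $\Delta(\lambda)$ and $\nabla(\lambda)$ for Weyl and induced modules. For $\lambda=\lambda_0+p\lambda_1$ dominant with $\lambda_0$ restricted, put
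$$\Delta^p(\lambda)=L(\lambda_0)\otimes\Delta(\lambda_1)^{[1]},\qquad \nabla_p(\lambda)=L(\lambda_0)\otimes\nabla(\lambda_1)^{[1]}.$$
For $p>h$, let $U_\zeta$ be Lusztig's quantum group at a $p$th root of unity. We use Lusztig's character formula in the following form.

**(LCF)** $\operatorname{ch}L(\lambda)=\operatorname{ch}L_\zeta(\lambda)$ for all restricted $\lambda\in W_p\cdot0$.

This holds for $p$ sufficiently large [AJS], but can fail for $p$ exponential in $h$ [W].

### Previous results

* The main theorem of Parshall and Scott [PS, Thm. 5.3(a)] says that $\operatorname{Ext}^n_{G_1}(\Delta^p(\lambda),\nabla_p(\mu))^{[-1]}$ has a good filtration if $\lambda,\mu$ are $p$-regular, $p\ge2h-2$ is odd, and Lusztig's formula holds. Their Theorem 6.2 allows one of the two modules to be replaced by $\Delta(\lambda)$ or $\nabla(\mu)$. Ko [K] later proved parity vanishing in singular blocks of quantum groups. I know of no extension of the good filtration theorem to singular weights.
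* For $p>h$, $H^n(G_1,\nabla(\mu))^{[-1]}$ has a good filtration, by Andersen–Jantzen [AJ] and Kumar–Lauritzen–Thomsen [KLT]. For smaller $p$, the general results known to me concern $n\le3$ (see [BNP] and its references) or depend on geometric vanishing hypotheses [BNPP]. Donkin's conjecture, in which $\nabla(\mu)$ is replaced by any module with a good filtration, is false [vdK].
* Mautner and Riche [MR] proved an analogue of Theorem B below for exotic coherent sheaves. For $p>h$ these sheaves are related to the principal block by [AR]. I therefore claim no novelty for Theorem B in regular blocks with $p>h$.

### New results

Let $\mathcal D$ be the bounded derived category of finite-dimensional $G$-modules. For $M,N\in\mathcal D$ put
$$\operatorname{Hom}^n(M,N)=\operatorname{Hom}_{\mathcal D}(M,N[n]),\qquad \mathsf H^n(M,N)=\operatorname{Ext}^n_{G_1}(M,N)^{[-1]},\qquad \mathsf H=\bigoplus_n\mathsf H^n .$$
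For weights, define
$$d(y)=\sum_{\alpha>0}\big(\lceil\langle y,\alpha^\vee\rangle/p\rceil-1\big),\qquad \ell(\lambda)=d(\lambda+\rho),\qquad \epsilon(\gamma)=\sum_{\alpha>0}\langle\gamma,\alpha^\vee\rangle .$$
Then $d(y+p\gamma)=d(y)+\epsilon(\gamma)$, and $\epsilon$ is even on the root lattice. All congruences are modulo $2$. A $G$-module has *sign* $e$ if $\epsilon(\gamma)\equiv e$ for all its weights $\gamma$. It is *acyclic* if its higher $G$-cohomology vanishes.

Following Cline, Parshall and Scott [CPS1], define the classes of *even* complexes
$$\mathcal E^L=\{M:\operatorname{Hom}^n(M,\nabla(\lambda))=0\text{ whenever }n\not\equiv\ell(\lambda)\},$$
$$\mathcal E^R=\{N:\operatorname{Hom}^n(\Delta(\lambda),N)=0\text{ whenever }n\not\equiv\ell(\lambda)\}.$$
Here $\lambda$ runs over all dominant weights, regular or not. We always have $\Delta(\lambda)[\ell(\lambda)]\in\mathcal E^L$ and $\nabla(\lambda)[\ell(\lambda)]\in\mathcal E^R$.

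**Theorem A.** *Let $p$ be any prime, $M\in\mathcal E^L$ and $N\in\mathcal E^R$. Then $\mathsf H^n(M,N)$ has sign $n$ and is acyclic, and $\operatorname{Hom}^n(M,N)\cong\mathsf H^n(M,N)^G$. In particular, $H^{\rm odd}(G_1,k)=0$ if $p$ is odd.*

**Theorem B.** *Suppose that $p$ is good for $G$, or that $G$ has type $C$. Let $M\in\mathcal E^L$ and $N\in\mathcal E^R$. Then $\mathsf H^n(M,N)$ has a good filtration, in which $\nabla(\nu)$ occurs $\dim\operatorname{Hom}^n(M\otimes\Delta(\nu)^{[1]},N)$ times. Moreover $N\otimes\nabla(\nu)^{[1]}[\epsilon(\nu)]\in\mathcal E^R$.*

*In particular, $\operatorname{Ext}^n_{G_1}(\Delta(\lambda),\nabla(\mu))^{[-1]}$ and $H^n(G_1,\nabla(\mu))^{[-1]}$ have good filtrations for all dominant $\lambda,\mu$ and all $n$.*

Theorem B covers every prime in types $A$ and $C$, and every $p\ge7$ in all types.

**Theorem C.** *Suppose that $p>h$ and that (LCF) holds. Let $\lambda,\mu$ be arbitrary dominant weights.*

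1. *$\Delta^p(\lambda)[\ell(\lambda)]\in\mathcal E^L$ and $\nabla_p(\mu)[\ell(\mu)]\in\mathcal E^R$.*
2. *For $M\in\{\Delta(\lambda),\Delta^p(\lambda)\}$ and $N\in\{\nabla(\mu),\nabla_p(\mu)\}$, every $\mathsf H^n(M,N)$ has a good filtration. The natural maps $\mathsf H^n(\Delta^p(\lambda),N)\to\mathsf H^n(\Delta(\lambda),N)$ and $\mathsf H^n(M,\nabla_p(\mu))\to\mathsf H^n(M,\nabla(\mu))$ are onto.*
3. *For all restricted $\lambda,\mu$, the module $\operatorname{Ext}^n_{G_1}(L(\lambda),L(\mu))^{[-1]}$ has a good filtration, in which $\nabla(\nu)$ occurs*
$$\dim\operatorname{Ext}^n_{U_\zeta}(L_\zeta(\lambda+p\nu),L_\zeta(\mu))$$
*times.*

When the Kazhdan–Lusztig equivalence is available, [K] expresses this last dimension through parabolic Kazhdan–Lusztig polynomials.

I do not remove (LCF) from the statement about simple modules, and I do not settle Theorem B for bad primes outside type $C$.

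### Method

No gradings are used. We show that tensoring with Frobenius twists of tilting modules preserves evenness. We first check this for minuscule and quasi-minuscule modules, a starting point borrowed from [AB] and [JMW]. Dimension shifting then gives Theorem A. To reach all tilting modules, we show that the homological size of a failure would double on passing from $T$ to $T\otimes T^*$, while finite generation of cohomology keeps it bounded. The doubling step adapts an argument of Mazorchuk and Ovsienko [MO].

## 2. Even complexes

We use the following standard facts [J, II.4, II.A, II.E].

* Modules with a good filtration are acyclic and are closed under tensor products.
* A finite-dimensional module $H$ has a good filtration if every $H\otimes\nabla(\nu)$ is acyclic.
* Each $\nabla(\nu)$ has a finite left resolution by tilting modules.
* Each finite-dimensional module has a finite right resolution by modules with good filtrations.

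Let $\mathbb D$ be the contravariant duality fixing the simple modules. It fixes tilting modules, commutes with tensor products and Frobenius twists, and exchanges $\mathcal E^L$ with $\mathcal E^R$. Both classes are closed under extensions, direct summands and even shifts.

Refine the dominance order to a total order $\prec$ in which each dominant weight has finitely many predecessors. The *leading weight* of $0\ne X\in\mathcal D$ is the largest dominant weight of its cohomology modules $H^\bullet(X)$. If the leading weight is $\preceq\lambda$, then
$$\operatorname{Hom}^n(\Delta(\lambda),X)=H^n(X)_\lambda,\qquad \operatorname{Hom}^{-n}(X,\nabla(\lambda))=(H^n(X)_\lambda)^*. \tag{2.1}$$

**Lemma 2.1** (see [CPS1]).

1. *If $M\in\mathcal E^L$ has leading weight $\lambda$ and $a:\Delta(\lambda)[m]\to M$ is nonzero, then $m\equiv\ell(\lambda)$ and the cone of $a$ lies in $\mathcal E^L$.*
2. *$\mathcal E^L$ is generated under extensions by the $\Delta(\lambda)[m]$ with $m\equiv\ell(\lambda)$, and $\mathcal E^R$ by the corresponding $\nabla(\lambda)[m]$.*
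3. *$\operatorname{Hom}^{\rm odd}(M,N)=0$ for $M\in\mathcal E^L$ and $N\in\mathcal E^R$.*

*Proof.* The map $\operatorname{Hom}^\bullet(M,\nabla(\mu))\to\operatorname{Hom}^\bullet(\Delta(\lambda)[m],\nabla(\mu))$ is onto for $\mu=\lambda$ by (2.1), and has zero target otherwise. This gives (1). The cone has a smaller $\lambda$-weight space in cohomology, so induction and duality give (2). Then (3) follows from the orthogonality of Weyl and induced modules. ∎

For $V$ of sign $e\in\{0,1\}$, write $N\star V=N\otimes V^{[1]}[e]$. Thus
$$\mathsf H^n(M,N\star V)=\mathsf H^{n+e}(M,N)\otimes V.\tag{2.2}$$
Let $\mathcal C$ be the class of finite-dimensional modules $V$ that have a sign and satisfy $\mathcal E^R\star V\subseteq\mathcal E^R$. By Lemma 2.1(2), it suffices to test this on the objects $\nabla(\lambda)[\ell(\lambda)]$. The class $\mathcal C$ contains $k$. It is closed under tensor products, direct summands, and extensions of modules of equal sign.

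**Lemma 2.2.** *If $Y\in\mathcal C$ contains a trivial submodule $k$, then $Y/k\in\mathcal C$.*

*Proof.* The map $\operatorname{Ext}^\bullet_G(\Delta(\mu),\nabla(\lambda))\to\operatorname{Ext}^\bullet_G(\Delta(\mu),\nabla(\lambda)\otimes Y^{[1]})$ is injective, because its source is concentrated in degree $0$. So the Ext groups for $Y/k$ are quotients of those for $Y$. ∎

## 3. Minuscule and quasi-minuscule modules

In this section $p$ is arbitrary.

### 3.1. Line bundles

Let $B$ be the negative Borel subgroup, $U$ its unipotent radical, and $P_i$ the minimal parabolic subgroup of the simple root $\alpha_i$. For a $B$-module $Z$ put
$$F(Z)=\bigoplus_{\mu,n}\operatorname{Ext}^n_B(\Delta(\mu),Z\otimes k_{-\rho})=\bigoplus_{\mu,n}\operatorname{Hom}^n\big(\Delta(\mu),R\operatorname{ind}_B^G(Z\otimes k_{-\rho})\big).$$
Give the $(\mu,n)$ summand the *parity* $n+\ell(\mu)$, and write $F(y)=F(k_y)$. By the tensor identity, a module $V$ of sign $e$ lies in $\mathcal C$ if and only if
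$$F(k_x\otimes V^{[1]})\text{ is concentrated in parity }d(x)+e\text{ for all strictly dominant }x.\tag{3.1}$$
Since $R\operatorname{ind}_B^{P_i}k_{-\rho}=0$, the functor $F$ kills all $P_i$-modules.

Let $t_i:U\to\mathbb G_a$ be the coordinate homomorphism of the root $-\alpha_i$. Fix $i$. For $0\le n\le p$, let $E_n(y)$ be the $B$-module with basis $e_0,\dots,e_{n-1}$, where $e_j$ has weight $y-j\alpha_i$ and $u\in U$ acts by $\exp(t_i(u)D)$, with $De_j=e_{j+1}$ and $e_n=0$. For $1\le n<p$ we have morphisms in $D^b(B)$,
$$k_y\xleftarrow{\ \pi\ }E_n(y)\xrightarrow{\ \partial\ }k_{y-n\alpha_i}[1],$$
where $\pi$ is the projection and $\partial$ is the class of the extension $E_{n+1}(y)$.

**Lemma 3.1.** *If $b=\langle y,\alpha_i^\vee\rangle$ satisfies $0<b<p$, then $d(s_iy)=d(y)-1$. Moreover, both morphisms $k_y\leftarrow E_b(y)\to k_{s_iy}[1]$ induce isomorphisms on $F(-\otimes L)$, for any $P_i$-module $L$.*

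*Proof.* The first claim holds because $s_i$ permutes the positive roots other than $\alpha_i$. The cones of the two morphisms are shifts of $E_{b-1}(y-\alpha_i)$ and $E_{b+1}(y)$. Each of these is zero or the restriction of a simple $P_i$-module. ∎

Call $y$ *mild* if $\langle y,\beta^\vee\rangle>-p$ for all $\beta>0$. The next lemma is a form of Bott's theorem for small weights (cf. [J, II.5]).

**Lemma 3.2.** *If $y$ is mild, then $F(y)$ is concentrated in parity $d(y)$.*

*Proof.* For strictly dominant $y$ this follows from Kempf's vanishing theorem. If some $\langle y,\alpha_i^\vee\rangle=0$, then $F(y)=0$. Otherwise $-p<\langle y,\alpha_i^\vee\rangle<0$ for some $i$. Then $s_iy$ is mild and is negative on fewer positive coroots. Apply Lemma 3.1 to $s_iy$ and use induction. ∎

**Corollary 3.3.** *Every minuscule module lies in $\mathcal C$.*

*Proof.* For such a module $V$, all weights $x+p\gamma$ of $k_x\otimes V^{[1]}$ are mild. So (3.1) holds. ∎

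### 3.2. Types $G_2$, $F_4$ and $E_8$

These groups have no minuscule modules. We use instead $V=\nabla(\alpha_0)$, where $\alpha_0$ is the highest short root. Its nonzero weights are the short roots. Classes of the wrong parity now occur, and we must show that they cancel.

Let $\eta_i\in H^1(B,k_{-p\alpha_i})$ be the class of $t_i^p$. Let $\xi_i\in H^2(B,k_{-p\alpha_i})$ be its Bockstein, formed using the $\mathbb Z$-form of $U$. Then $\xi_i$ is inflated from a generator of the one-dimensional part of $H^2(\mathbb G_a,k)$ of polynomial degree $p$ [J, I.4.22–4.27]. These classes act on $F$ by cup product. Up to sign, they commute with maps induced by morphisms in $D^b(B)$.

Suppose that $i$ and $j$ are adjacent nodes. By the commutator formula, $t_i\cup t_j$ is, up to sign, the coboundary of a coordinate for the root $-\alpha_i-\alpha_j$. Taking $p$th powers gives $\eta_i\eta_j=0$. The Bockstein is a derivation, so $\xi_i\eta_j=\eta_i\xi_j$.

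For $\beta=\sum m_i\alpha_i$ with all $m_i\ge0$, write $\xi^\beta=\prod\xi_i^{m_i}$. The support of a positive root $\alpha$ is connected. Hence
$$\theta_\alpha=\eta_i\,\xi^{\alpha-\alpha_i}$$
is independent of the choice of $i$ in that support.

Call a pair $(y,\alpha)$ *critical* if $\alpha$ is a positive short root, $0<\langle y,\alpha^\vee\rangle\le p$, and
$$\langle y,\beta^\vee\rangle>-p,\qquad \langle y-p\alpha,\beta^\vee\rangle>-p\qquad\text{for all positive roots }\beta\ne\alpha.$$

**Lemma 3.4.** *If $(y,\alpha)$ is critical, then every class of parity $d(y)+1$ in $F(y-p\alpha)$ lies in $\theta_\alpha F(y)$.*

*Proof.* We use induction on the height of $\alpha$.

Suppose first that $\alpha=\alpha_i$. Let $L$ be the simple $P_i$-module with weights $\omega_i$ and $\omega_i-\alpha_i$. Then $Z=k_{y-p\omega_i}\otimes L^{[1]}$ is an extension of $k_y$ by $k_{y-p\alpha_i}$ with class $\pm\eta_i$. By the long exact sequence, it suffices to show that $F(Z)$ is concentrated in parity $d(y)$.

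If $\langle y,\alpha_i^\vee\rangle=p$, then $Z$ is a $P_i$-module and $F(Z)=0$. Otherwise Lemma 3.1 gives a parity-reversing isomorphism
$$F(k_{s_i(y-p\omega_i)}\otimes L^{[1]})\cong F(Z).$$
The module on the left has weights $s_iy$ and $s_i(y-p\alpha_i)$. Both are mild, and their $d$-values are $d(y)-1$ and $d(y)+1$. Lemma 3.2 completes this case.

Now suppose that $\alpha$ is not simple. Choose $i$ with $\langle\alpha,\alpha_i^\vee\rangle>0$. This number equals $1$ because $\alpha$ is short. Both $\alpha_i^\vee$ and $\alpha^\vee-\alpha_i^\vee$ are positive coroots on which $\alpha$ takes the value $1$. By criticality, $y$ is positive on both. Hence $b=\langle y,\alpha_i^\vee\rangle$ satisfies $0<b<p$.

Put $y'=s_iy$ and $\alpha'=s_i\alpha=\alpha-\alpha_i$. The values of $y'$ and $y'-p\alpha'$ on $\alpha_i^\vee$ are $-b$ and $p-b$. Since $s_i$ permutes the other positive roots, $(y',\alpha')$ is critical.

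Let $\kappa:E_b(y)\to E_{p-b}(y')[1]$ be the class of the extension $E_p(y)$. Then, for some $c\in k$,
$$\pi\kappa=\partial:E_b(y)\to k_{y'}[1],\qquad \partial\kappa=c\,\xi_i\pi:E_b(y)\to k_{y-p\alpha_i}[2].\tag{3.2}$$
The first identity is clear. For the second, $\partial\kappa$ is represented up to sign by
$$0\to k_{y-p\alpha_i}\to E_{p-b+1}(y')\to E_p(y)\to E_b(y)\to0 .$$
This sequence maps, by the identity, the inclusion, the identity and $\pi$, to
$$0\to k_{y-p\alpha_i}\to E_p(y-\alpha_i)\to E_p(y)\to k_y\to0 .$$
The class of the latter is inflated from the degree $p$ part of $H^2(\mathbb G_a,k)$, so it is a multiple of $\xi_i$.

Let $w\in F(y-p\alpha)$ have parity $d(y)+1$. Lemma 3.1 gives isomorphisms
$$F(y'-p\alpha')\xleftarrow{\ \pi\ }F(E_{p-b}(y'-p\alpha'))\xrightarrow{\ \partial\ }F(y-p\alpha).$$
Write $w=\partial w'$. Then $\pi w'$ has parity $d(y')+1$. By induction, $\pi w'=\theta_{\alpha'}u'$ for some $u'\in F(y')$. By Lemma 3.1 again, $u'=\partial u=\pi\kappa u$ for some $u\in F(E_b(y))$. It follows that $w'=\pm\theta_{\alpha'}\kappa u$. Now (3.2) gives
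$$w=\pm c\,\theta_{\alpha'}\xi_i\,\pi u=\pm c\,\theta_\alpha\,\pi u.\qquad∎$$

Let $V^j$ be the sum of the weight spaces of $V$ of height $-j$. Let $f_i$ be the Chevalley generator of weight $-\alpha_i$, and put $f=\sum f_i$.

**Lemma 3.5.** *The map $f:V^j\to V^{j+1}$ is onto for $0\le j<p$.*

*Proof.* For $j=0$, both spaces have dimension equal to the number of short simple roots. A vector in the kernel is killed by each $f_i$, and by each $f_i^{(n)}$ with $n\ge2$ for weight reasons. So it is $U$-invariant. But $V^U$ is the lowest weight space, so the kernel is zero.

Let $j\ge1$. If $\beta$ and $\beta+\alpha_i$ are positive short roots, then $-\beta$ and $-\beta-\alpha_i$ form an $\alpha_i$-string of length two. So $f_i:V_{-\beta}\to V_{-\beta-\alpha_i}$ is an isomorphism. This settles $G_2$, whose positive short roots form a chain.

In $F_4$, the positive short roots, listed by height in Bourbaki's numbering, are
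$$0010,\,0001;\quad 0110,\,0011;\quad 1110,\,0111;\quad 1111,\,0121;\quad 1121;\quad 1221;\quad 1231;\quad 1232 .$$
The three $2\times2$ matrices of $f$ each have exactly three nonzero entries, so they are invertible. The remaining maps with nonzero target are nonzero maps onto lines.

In $E_8$ we have $V=\mathfrak g$. Springer [S, §2] proves surjectivity for all $j\ge1$ in good characteristic, and it also holds in characteristic $0$. This leaves $p\le5$, and so $j\le4$. For $j=1$, the matrix is a signed incidence matrix of a tree, which is onto over $\mathbb Z$. For $j=2,3,4$, it is a $7\times7$ matrix with entries $0,\pm1$ and nonzero determinant. From the list of roots, the determinant expansion has $2$, $3$ and $2$ nonzero terms respectively. So the determinant is prime to $p$ when $j<p$. ∎

**Proposition 3.6.** *In types $G_2$, $F_4$ and $E_8$, both $\nabla(\alpha_0)$ and the tilting module $T(\alpha_0)$ lie in $\mathcal C$.*

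*Proof.* Let $x$ be strictly dominant. Filtering $V$ by height gives a spectral sequence converging to $F(k_x\otimes V^{[1]})$, with
$$E_1=\bigoplus_\gamma V_\gamma\otimes F(x+p\gamma),\qquad d_1=\pm\sum_i f_i\otimes\eta_i .$$
A short root $\gamma$ satisfies $|\langle\gamma,\beta^\vee\rangle|\le1$ for all roots $\beta\neq\pm\gamma$. Hence $x+p\gamma$ is mild unless $\gamma=-\alpha$ with $(x,\alpha)$ critical. In that case $\operatorname{ht}\alpha\le\langle x,\alpha^\vee\rangle\le p$.

For $u\in F(x)$, define linear maps on weight vectors by
$$\phi_u(v)=v\otimes\xi^\beta u\quad(v\in V_{-\beta},\ \beta\ge0),\qquad \psi_u(v)=v\otimes\theta_\alpha u\quad(v\in V_{-\alpha},\ \alpha>0).$$
By Lemmas 3.2 and 3.4, the part of $E_1$ of parity $d(x)+1$ is spanned by the spaces $\psi_u(V^{j+1})$ with $0\le j<p$. By the definition of $\theta$, we have $d_1\phi_u=\pm\psi_uf$. Lemma 3.5 therefore shows that this whole part consists of boundaries. This proves (3.1) for $V$.

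Finally, $T(\alpha_0)$ is filtered by $V$ and trivial modules. ∎

## 4. Proof of Theorem A

Call the minuscule modules the *generators*. In types $G_2$, $F_4$ and $E_8$, let $T(\alpha_0)$ be the only generator. The generators are tilting, lie in $\mathcal C$, and are permuted by $V\mapsto V^*$.

Their direct sum has the character of a faithful representation of the corresponding complex group. Every irreducible complex representation occurs in a tensor power of that representation. Hence every $\nabla(\nu)$ occurs in a good filtration of some tensor product of generators. In particular, every weight occurs in some module in $\mathcal C$.

**Lemma 4.1.** *There are modules $Y_r\in\mathcal C$ ($r\ge1$), each containing $k$, with the following property. For each finite-dimensional $G$-module $H$ and all large $r$, the module $H\otimes Y_r$ has a good filtration, and $(H\otimes Y_r)^G\ne0$ if $0$ is a weight of $H$.*

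*Proof.* Let $St_r=\nabla((p^r-1)\rho)$. The functor $S\mapsto St_r\otimes S^{[r]}$ is an equivalence onto a union of blocks. It takes induced modules to induced modules [J, II.3.19, II.10.5].

Choose a tensor product of generators in whose good filtration $St_r$ occurs. Its component in these blocks is $Z=St_r\otimes S^{[r]}$, with $S\ne0$ tilting. Both $Z$ and $Z^*$ lie in $\mathcal C$. Put $Y_r=Z\otimes Z^*$, so that
$$H\otimes Y_r\cong(H\otimes St_r)\otimes\big(St_r\otimes(S\otimes S^*)^{[r]}\big).$$
The second factor has a good filtration. For large $r$, Kempf's theorem shows that the first is filtered by the modules $\nabla((p^r-1)\rho+\gamma)$, where $\gamma$ runs over the weights of $H$. Finally, $(H\otimes Y_r)^G$ contains $\operatorname{Hom}_G(St_r,H\otimes St_r)$, whose dimension is $\dim H_0$. ∎

Fix $M\in\mathcal E^L$ and $N\in\mathcal E^R$, and abbreviate $\mathsf H^b=\mathsf H^b(M,N)$. These modules are finite-dimensional and vanish for $b\ll0$. For any $V$ there is the Lyndon–Hochschild–Serre spectral sequence
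$$E_2^{a,b}=H^a(G,\mathsf H^b\otimes V)\Longrightarrow\operatorname{Hom}^{a+b}(M,N\otimes V^{[1]}).\tag{4.1}$$

*The sign.* Let $\gamma$ be a weight of $\mathsf H^n$. Choose $V'\in\mathcal C$ having the weight $-\gamma$, and take $V=V'\otimes Y_r$ with $r$ large. By Lemma 4.1, $E_2^{a,b}=0$ for $a>0$ and $b\le n$, while $E_2^{0,n}\ne0$. So $\operatorname{Hom}^n(M,N\otimes V^{[1]})\ne0$. Since $V\in\mathcal C$ has sign $\epsilon(\gamma)$, Lemma 2.1(3) gives $n\equiv\epsilon(\gamma)$.

*Acyclicity.* We prove by induction on $n$ that $\mathsf H^n\otimes V$ is acyclic for every $V\in\mathcal C$ of sign $0$. If $n$ is odd, this module has no weights in the root lattice, so all its cohomology vanishes.

Let $n$ be even. By induction, no differential leaves $E_2^{1,n}$ in (4.1), and none enters it. So it is a subquotient of $\operatorname{Hom}^{n+1}(M,N\star V)=0$. Thus
$$H^1(G,\mathsf H^n\otimes V)=0\quad\text{for all }V\in\mathcal C\text{ of sign }0 .$$
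Given $V$, choose $r$ such that $\mathsf H^n\otimes V\otimes Y_r$ is acyclic. Then for $a\ge1$,
$$H^{a+1}(G,\mathsf H^n\otimes V)\cong H^a\big(G,\mathsf H^n\otimes V\otimes(Y_r/k)\big).$$
By Lemma 2.2, $V\otimes(Y_r/k)$ is again in $\mathcal C$ and has sign $0$. Induction on $a$ proves acyclicity.

Now (4.1) with $V=k$ gives $\operatorname{Hom}^n(M,N)\cong(\mathsf H^n)^G$.

Finally, take $M=N=k[\ell(0)]$. A weight $\gamma$ of $H^n(G_1,k)^{[-1]}$ satisfies $\epsilon(\gamma)\equiv n$, and $p\gamma$ lies in the root lattice. For odd $p$ this forces $n$ to be even. ∎

## 5. Proof of Theorem B

For $X\in\mathcal D$ not in $\mathcal E^R$, define its *defect* to be the $\prec$-largest $\lambda$ such that $\operatorname{Hom}^n(\Delta(\lambda),X)\ne0$ for some $n\not\equiv\ell(\lambda)$.

**Lemma 5.1.** *If $X$ has defect $\lambda$, then there is a distinguished triangle*
$$X\to N\xrightarrow{\,g\,}K\to X[1]$$
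*with $N\in\mathcal E^R$, with $K\in\mathcal E^L$ of leading weight $\lambda$, and with $\operatorname{Hom}^\bullet(\Delta(\lambda),g)=0$. The object $K$ lies in $\mathcal E^R$ or has defect $\prec\lambda$.*

*Proof.* Put
$$K_\lambda=\bigoplus_{n\not\equiv\ell(\lambda)}\operatorname{Hom}^n(\Delta(\lambda),X)\otimes\Delta(\lambda)[1-n]\in\mathcal E^L,$$
and let $X'$ be the cone of the evaluation map $K_\lambda[-1]\to X$. By (2.1), $X'$ lies in $\mathcal E^R$ or has smaller defect. By induction there is a triangle $X'\to N\to K'$ with $N\in\mathcal E^R$, where $K'\in\mathcal E^L$ is zero or has leading weight $\prec\lambda$.

Let $K$ be the cone of the composite $X\to N$. The octahedral axiom gives a triangle $K_\lambda\to K\to K'$. Hence $K\in\mathcal E^L$ has leading weight $\lambda$, and
$$\operatorname{Hom}^\bullet(\Delta(\lambda),K)=\operatorname{Hom}^\bullet(\Delta(\lambda),K_\lambda).$$
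This space is concentrated in degrees $\equiv\ell(\lambda)$, and it injects into $\operatorname{Hom}^{\bullet+1}(\Delta(\lambda),X)$. The remaining claims follow. ∎

Start with $X_0=X$ and apply the lemma repeatedly. This gives triangles
$$X_i\to N_i\xrightarrow{\,g_i\,}X_{i+1}\to X_i[1]\qquad(0\le i<\delta),\tag{5.1}$$
stopping at the first $\delta\ge0$ with $X_\delta\in\mathcal E^R$. The process stops because the defects decrease. Fix such choices for each $X$, write $\delta=\delta(X)$, and put $N_\delta=X_\delta$.

Call $X$ *admissible* if $\mathsf H^n(M,X)$ has sign $n$ for all $M\in\mathcal E^L$ and all $n$. By Theorem A and (2.2), $N\star V$ is admissible whenever $N\in\mathcal E^R$ and $V$ has a sign.

**Lemma 5.2 (doubling).** *Let $X$ be admissible and $\delta=\delta(X)$.*

1. *$H^a(G,\mathsf H(M,X))=0$ for $a>\delta$ and $M\in\mathcal E^L$.*
2. *If $\delta\ge1$, then $H^{2\delta}(G,\mathsf H(\mathbb DX,X))\ne0$.*

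*Proof.* Suppose that $X_i$ is admissible. The connecting morphism in (5.1) restricts to an element of $\mathsf H^1(X_{i+1},X_i)^G$. This space is zero, because $X_{i+1}\in\mathcal E^L$ and so the module has sign $1$. Hence the triangle splits over $G_1$, and $X_{i+1}$ is admissible too. Therefore
$$0\to X\to N_0\to\cdots\to N_\delta\to0$$
is split exact in $D^b(G_1)$, and so is its image under $\mathbb D$. By Theorem A, $\mathsf H(M,N_\bullet)$ is an acyclic resolution of $\mathsf H(M,X)$. This proves (1).

Likewise, the total complex of $\mathsf H(\mathbb DN_i,N_j)$, for $0\le i,j\le\delta$, is an acyclic resolution of $\mathsf H(\mathbb DX,X)$. By Theorem A, the invariants of its terms are the spaces $\operatorname{Hom}^\bullet(\mathbb DN_i,N_j)$. Put $K=X_\delta$ and $g=g_{\delta-1}$. Then $H^{2\delta}(G,\mathsf H(\mathbb DX,X))$ is the quotient of $\operatorname{Hom}^\bullet(\mathbb DK,K)$ by the span of the morphisms that factor through $g$ or through $\mathbb Dg$.

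Let $\lambda$ be the common leading weight of $K$ and $\mathbb DK$. By (2.1) and Lemma 5.1, a morphism factoring through $g$ induces the zero map $H^\bullet(\mathbb DK)_\lambda\to H^\bullet(K)_\lambda$. By duality, so does a morphism factoring through $\mathbb Dg$. It remains to find a morphism that induces a nonzero map.

Both $K$ and $\mathbb DK$ lie in $\mathcal E^L\cap\mathcal E^R$. Choose nonzero morphisms
$$a:\Delta(\lambda)[m]\to\mathbb DK,\qquad u:\Delta(\lambda)[m']\to K.$$
By Lemma 2.1(1), $m\equiv m'$ and the cone of $a$ lies in $\mathcal E^L$. By Lemma 2.1(3), the obstruction to extending $u[m-m']$ along $a$ vanishes. Any such extension is nonzero on the $\lambda$-weight space. ∎

The hypothesis on $p$ in Theorem B enters only through the next lemma.

**Lemma 5.3.** *Suppose that $p$ is good or that $G$ has type $C$. Let $W$ be a finite-dimensional $G$-module and $A=H^\bullet(G_1,W)^{[-1]}$. There is a constant $c$ such that $H^a(G,A\otimes T)=0$ for all $a>c$ and all tilting modules $T$.*

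*Proof.* In types $A$ and $C$, let $\mathfrak a=\mathfrak{gl}(E)$, where $E$ is the natural module. In the other types $p$ is odd and good, and we let $\mathfrak a=\mathfrak g$.

The module $A$ is a finitely generated, graded, $G$-equivariant module over the polynomial ring $S=S(\mathfrak a^*)$ ([FS, Thm. 1.5], [J, I.9.20]). Each graded piece of $S$ has a good filtration. For $\mathfrak g$ this is [AJ, 4.4]. For $\mathfrak{gl}(E)$ it holds over $GL(E)$ by the Cauchy filtration, and restriction to $SL(E)$ or $Sp(E)$ preserves good filtrations [D, Appendix A].

By Hilbert's syzygy theorem, $A$ has a finite equivariant resolution by finitely generated graded free $S$-modules. Filtering by the degrees of generators, each term has a finite filtration with sections $S\otimes W'$, where $W'$ is finite-dimensional. Each $W'$ has a finite right resolution by modules with good filtrations. Take $c$ to be the largest length of these finitely many resolutions. ∎

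*Proof of Theorem B.* We first show that every tilting module $T$ that has a sign lies in $\mathcal C$. Suppose not. Then $\delta(N\star T)\ge1$ for some $N=\nabla(\mu)[\ell(\mu)]$. Put
$$A=\mathsf H(\mathbb DN,N),\qquad T_0=T,\qquad T_{j+1}=T_j^*\otimes T_j,\qquad \delta_j=\delta(N\star T_j).$$
Since $\mathbb DT_j\cong T_j$, there are isomorphisms of ungraded $G$-modules
$$\mathsf H\big(\mathbb D(N\star T_j),N\star T_j\big)\cong A\otimes T_{j+1}\cong\mathsf H(\mathbb DN,N\star T_{j+1}).$$
If $\delta_j\ge1$, then Lemma 5.2(2) gives $H^{2\delta_j}(G,A\otimes T_{j+1})\ne0$. Lemma 5.2(1) then gives $\delta_{j+1}\ge2\delta_j$. So these nonzero cohomology groups occur in unbounded degrees, which contradicts Lemma 5.3.

Now let $M\in\mathcal E^L$ and $N\in\mathcal E^R$ be arbitrary. By Theorem A and (2.2), $\mathsf H^n(M,N)\otimes T$ is acyclic for every tilting module $T$. Resolving $\nabla(\nu)$ on the left by tilting modules shows that $\mathsf H^n(M,N)\otimes\nabla(\nu)$ is acyclic. Hence $\mathsf H^n(M,N)$ has a good filtration.

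For $V$ with a good filtration, (4.1) now gives
$$\operatorname{Hom}^n(M,N\otimes V^{[1]})=(\mathsf H^n(M,N)\otimes V)^G .$$
Taking $V=\Delta(\nu)^*$ gives the multiplicity formula. Taking $V=\nabla(\nu)$ and comparing signs gives $\nabla(\nu)\in\mathcal C$. ∎

## 6. Proof of Theorem C

Assume that $p>h$ and that (LCF) holds. Write $|x|$ for the length in $W_p$ with respect to the walls of the fundamental alcove $C$. Let $\Theta_s$ be the wall-crossing functor on the principal block attached to a simple reflection $s$. We use the standard facts on translation functors in [J, II.7].

Suppose that $x<xs$, with $x\cdot0$ and $xs\cdot0$ dominant, and put $L=L(x\cdot0)$. There is a complex $L\hookrightarrow\Theta_sL\twoheadrightarrow L$, whose maps are unique up to scalars. Let $\beta_sL$ be its middle cohomology. The next lemma is a standard consequence of Lusztig's formula. We include a proof because restricted weights need not lie in the Jantzen region.

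**Lemma 6.1.** *If $x\cdot0$ and $xs\cdot0$ are restricted, then $L(xs\cdot0)$ is a direct summand of $\beta_sL$.*

*Proof.* Work with the integral quantum group over a complete discrete valuation ring $\mathcal O$ with residue field $k$, as in [PS, §2]. Lattices decompose by linkage classes, so $\Theta_s$ is defined over $\mathcal O$.

A lattice $\widetilde L$ in $L_\zeta(x\cdot0)$ reduces to $L$, by (LCF). Scale the quantum maps $\widetilde L\to\Theta_s\widetilde L\to\widetilde L$ so that they are integral with nonzero reductions. The reductions are then injective and surjective respectively. So the middle cohomology is a lattice $\widetilde Q$ in $\beta_sL_\zeta(x\cdot0)$ that reduces to $\beta_sL$.

The module $\beta_sL_\zeta(x\cdot0)$ is semisimple, by the quantum Lusztig formula [J, II.C, II.H.12]. Its highest weight $xs\cdot0$ has multiplicity one. Intersecting $\widetilde Q$ with the summand $L_\zeta(xs\cdot0)$, and projecting $\widetilde Q$ to that summand, gives maps of lattices
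$$\widetilde L'\to\widetilde Q\to\widetilde L''.$$
Both maps are bijective on the highest weight space. By (LCF), the outer lattices both reduce to $L(xs\cdot0)$. The reduced composite is nonzero, and is therefore an isomorphism. ∎

Translation to a wall identifies Weyl modules of opposite parities, so it does not preserve even complexes in general. To handle singular weights we use the braid group action.

By Bezrukavnikov and Riche [BR], for $p>h$ the diagrammatic Hecke category of $W_p$ acts on the right on the principal block, with its generators acting by the functors $\Theta_s$. Consider the Rouquier complexes
$$R_s=[\mathrm{id}\to\Theta_s],\qquad R_s^{-1}=[\Theta_s\to\mathrm{id}],$$
with $\Theta_s$ in degree $0$. They are mutually inverse and satisfy the braid relations [ARV, §6]. So they define functors $Z\mapsto ZR_v$, for $v\in W_p$, on the derived category of the block.

The one-colour relations of the Hecke category give $\Theta_s(ZR_s)\cong\Theta_sZ$. They also show that the differentials $Z\to\Theta_sZ$ and $\Theta_sZ\to Z$ become split injective and split surjective after applying $\Theta_s$. So both are nonzero whenever $\Theta_sZ\ne0$. For $Z=L(x\cdot0)$ or $\nabla(x\cdot0)$, with $x<xs$ as above, the relevant Hom spaces are one-dimensional. These differentials are therefore the usual maps, up to scalars.

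Consequently $\nabla(x\cdot0)R_s\cong\nabla(xs\cdot0)$, and there are distinguished triangles
$$L[-1]\to\beta_sL\to LR_s\to,\qquad LR_s^{-1}\to\beta_sL\to L[1]\to.\tag{6.1}$$

Fix a weight $\mu$ in the closure of $C$. Let $W_J$ be its stabilizer for the dot action, $W^J$ the set of minimal representatives of $W_p/W_J$, and $T_0^\mu$ the translation functor.

**Proposition 6.2.** *If $x\cdot0$ is restricted and $v\in W^J$, then*
$$T_0^\mu\big(L(x\cdot0)R_v\big)[\,|x|+|v|\,]\in\mathcal E^R .$$

*Proof.* We use induction on $|x|$, for all $v$ at once.

Let $x=1$. Write $v=uz$, with $u$ in the finite Weyl group, $z\cdot0$ dominant and $|v|=|u|+|z|$. Then $z\in W^J$. Since $\Theta_sk=0$ for the finite simple reflections $s$, we have
$$kR_v\cong\nabla(z\cdot0)[\,|u|\,].$$
Its translate is zero unless $z\cdot\mu$ is dominant. In that case the translate is $\nabla(z\cdot\mu)[\,|u|\,]$, and $\ell(z\cdot\mu)=|z|$ because $z\cdot\mu$ lies in the upper closure of $z\cdot C$. The claim follows.

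For the inductive step, let $x<xs$ with $xs\cdot0$ restricted. Then $x\cdot0$ is restricted too. Put $L=L(x\cdot0)$ and $L'=L(xs\cdot0)$. By Deodhar's lemma, there are two cases.

*Case 1: $sv\in W^J$.* Apply $T_0^\mu(-\,R_v)$ to the first triangle of (6.1) if $sv>v$, and to the second if $sv<v$. This exhibits $T_0^\mu((\beta_sL)R_v)$ as an extension of $T_0^\mu(LR_{sv})$ and an odd shift of $T_0^\mu(LR_v)$. By induction, its shift by $|x|+1+|v|$ lies in $\mathcal E^R$. Lemma 6.1 gives the claim for $L'$.

*Case 2: $sv=vt>v$ with $t\in J$.* Since $\Theta_sL'=0$, we have $L'R_s\cong L'[1]$. So $Z=L'R_v$ satisfies
$$ZR_t\cong L'R_sR_v\cong Z[1].$$
Applying $\Theta_t$ gives $\Theta_tZ\cong\Theta_tZ[1]$, and boundedness forces $\Theta_tZ=0$. A simple module killed by $\Theta_t$, with $t\in J$, is killed by $T_0^\mu$ [J, II.7.15]. Both functors are exact, so $T_0^\mu Z=0$. ∎

*Proof of Theorem C.* (1) Let $\lambda_0$ be restricted, and let $x\cdot C$ be the alcove containing it in its upper closure. Write $\lambda_0=x\cdot\mu$. Then $x\cdot0$ is restricted, $\ell(\lambda_0)=|x|$, and $T_0^\mu L(x\cdot0)=L(\lambda_0)$. Proposition 6.2 with $v=1$ gives $L(\lambda_0)[\ell(\lambda_0)]\in\mathcal E^R$.

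Since $\ell(\lambda_0+p\lambda_1)=\ell(\lambda_0)+\epsilon(\lambda_1)$, Theorem B gives $\nabla_p(\lambda)[\ell(\lambda)]\in\mathcal E^R$. Duality gives the statement for $\Delta^p(\lambda)$.

(2) The good filtrations exist by (1) and Theorem B. By Lemma 2.1(1), the cone of $\Delta(\lambda)[\ell(\lambda)]\to\Delta^p(\lambda)[\ell(\lambda)]$ lies in $\mathcal E^L$. By Theorem A, the connecting maps in the long exact sequence for $\mathsf H^\bullet(-,N)$ go between modules of opposite signs, so they vanish. This proves the first surjectivity, and the second is dual.

(3) By Theorem B, the multiplicity of $\nabla(\nu)$ is $\dim\operatorname{Ext}^n_G(\Delta^p(\lambda+p\nu),L(\mu))$. By translation, (LCF) extends to all restricted weights. Hence these two modules are reductions of lattices in $L_\zeta(\lambda+p\nu)$ and $L_\zeta(\mu)$.

Compute Ext between the lattices over a sufficiently large generalized $q$-Schur order ([CPS2], [PS, §2.3]). This gives a complex of finitely generated free $\mathcal O$-modules. Its special fibre computes Ext over $G$, and its generic fibre computes Ext over $U_\zeta$. Torsion in its cohomology would contribute to the special fibre in two consecutive degrees. That is impossible by (1) and Lemma 2.1(3), so the two dimensions agree. ∎
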